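\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\La}{\mathsf{L}}
\newcommand{\Eu}{\mathsf{E}}
\DeclareMathOperator{\re}{Re}

\title{Braids in the equal mass $N$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every braid is realized in the planar Newtonian problem of $N\ge4$ equal masses, at every negative energy and every angular momentum, zero included. The realizing solutions are collision-free and close up after an arbitrarily small rotation. If the angular momentum is left free they can be made to close up exactly, so every braid that permutes its strands cyclically comes from a choreography. The solutions contain a tight binary which travels among the other bodies and may change its members at each encounter.
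\end{abstract}

\maketitle

\section{Introduction}

One of the oldest ways to describe an orbit is to list the surfaces it crosses \cite{MH}. For three bodies in the plane the natural list is the sequence of syzygies. Dullin and Montgomery \cite{DM} found all such sequences for Euler's two center problem, as a step towards finding those of the true three-body problem. Once its stutters are cancelled, a periodic syzygy sequence describes a braid on three strands, up to reflection and full twists. In this form the question makes sense for any number of bodies: \emph{is every braid realized by a periodic solution of Newton's equations?} It goes back to Moore \cite{Moore} and is the third of the four questions in Montgomery's book \cite{Book}.

For strong forces most braids are realized by minimizing the action \cite{Mont98}. For gravity the minimizers may collide. Moeckel and Montgomery \cite{MM} used the dynamics near triple collision instead. They realized every pure braid type for three nearly equal masses with small nonzero angular momentum, and left zero and large angular momentum open. For $N\ge 4$ the literature contains special families, such as simple choreographies \cite{Yu,KKS2}, cables of central configurations \cite{FG} and the pseudo-Anosov examples of \cite{KKS}, where the general question is described as wide open. Here we answer it for all $N\ge4$ when the masses are equal, with no restriction on the angular momentum. The proof uses no computer. It does not settle the case of three bodies with zero angular momentum.

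\section{Symbolic dynamics}

Let $q_1,\dots,q_N\in\C$ be the positions of $N$ unit masses with center of mass at the origin, moving according to
\[
 \ddot q_i=\sum_{k\ne i}\frac{q_k-q_i}{|q_k-q_i|^3}.
\]
Write $h$ for the energy and $J$ for the angular momentum. Since the masses are equal we may number the bodies from left to right, and renumber them whenever their order changes.

The $i$th window consists of the configurations in which bodies $i$ and $i+1$ lie on one vertical line. Record $\sigma_i$ when they pass each other counterclockwise and $\sigma_i^{-1}$ when they pass clockwise. A closed collision-free curve of unordered configurations then spells a word in the braid group $B_N$. The conjugacy class of this word is the free homotopy class of the curve.

\begin{defn}
A collision-free solution \emph{realizes} $\beta\in B_N$ with \emph{closing angle} $\Theta\in(-\pi,\pi)$ if the following holds for some $T>0$. The state at time $t+T$ is the state at time $t$ rotated by $\Theta$ and relabelled. The motion during $[0,T]$, followed by the rigid rotation through $-\Theta$, spells a conjugate of $\beta$.
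\end{defn}

\section{Main results: braids of $N\geq4$ equal masses}

\begin{thm}\label{thm:main}
Let $N\ge4$, $\beta\in B_N$, $h<0$, $J\in\R$ and $\varepsilon>0$. There are infinitely many solutions with energy $h$ and angular momentum $J$ that realize $\beta$ with closing angle $|\Theta|<\varepsilon$.
\end{thm}

So every braid type occurs on every integral manifold of negative energy. Both hypotheses are needed. If $h\ge0$ the moment of inertia is strictly convex and no solution closes up. If $N=3$ and $|h|J^2$ is large, the Hill region is disconnected and the same two bodies are closest forever \cite{MB}, which excludes most braids.

\begin{thm}\label{thm:abs}
Let $N\ge4$, $\beta\in B_N$ and $h<0$. There are infinitely many solutions with energy $h$ that realize $\beta$ with closing angle $\Theta=0$.
\end{thm}

\begin{cor}
For $N\ge4$ equal masses, every free homotopy class of the collision-free configuration space contains a periodic solution. Every braid whose permutation is an $N$-cycle is realized by a simple choreography.
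\end{cor}

\begin{proof}
Apply theorem \ref{thm:abs}. If the permutation is trivial, the solution has period $T$. If it is an $N$-cycle, the bodies follow one closed curve at equal time intervals.
\end{proof}

\section{Heart of the proof}\label{sec:heart}

Our solutions have two scales. Two bodies form a binary of size $1$, which holds nearly all the energy. The others are at distances of order $D\gg1$, close to a line. Seen from afar, the binary is one particle that collides with its neighbours and rebounds at whatever speed is needed. Seen from nearby, each collision is an encounter of three bodies with small angular momentum, and the braiding takes place there.

A binary has served as an energy source in the constructions of noncollision singularities \cite{MaMc,Gerver,Xia}. The shadowing of collision chains comes from Poincar\'e's solutions of the second species \cite{BN}. The three-body mechanism, built on the eccentric Lagrange orbit and the spirals at Euler's restpoint, is due to Moeckel \cite{Moe81,Moe89,MM}; see also \cite{Dev}. We need sharper forms of it, and we prove them.

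This section states three propositions and uses them to choose an itinerary for a given braid.

\subsection{Chains}\label{sec:chains}
A \emph{cluster} is a set $A$ of fewer than $N$ consecutive indices. The \emph{$A$-system} is the Newtonian problem in which the bodies of $A$ are replaced by one particle of mass $|A|$.

A \emph{chain} is a cyclic sequence of \emph{arcs} separated by \emph{junctions}, each with its own cluster. An arc with cluster $A$ is a solution of the $A$-system with no collision in its interior. The cluster $C$ of an adjacent junction is either $A$, or $A$ with one more index. In the first case the arc has no collision at that end. In the second case the two particles that make up $C$ collide there, and no others do; we merge them, keeping their total momentum. Either way the arc gives a state $z$ of the $C$-system. We require the two arcs at each junction to give the same $z$. The energy may jump.

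An arc is a \emph{stay} if it has no collisions. It is a \emph{bounce} if $A$ collides with the same neighbour at both ends, and a \emph{crossing} if $A$ collides with opposite neighbours.

Let $x=w^2$ join two colliding particles of total mass $M$. Let $f$ be the tidal acceleration on $x$, and put $E=\frac12|\dot x|^2-M/|x|$. With $'=|x|\,d/dt$, Levi-Civita's equations are
\begin{equation}\label{LC}
 w''=\tfrac12Ew+\tfrac12|w|^2\bar wf,\qquad E'=2\re(\bar w\bar w'f),\qquad 2|w'|^2=M+E|w|^2 .
\end{equation}
So solutions near a collision have analytic coordinates $(z,\chi,E,G,t^*)$, all read at pericenter. Here $\chi$ is the direction of the line spanned by $w'^2$, $G=x\wedge\dot x$, and $t^*$ is the time. Collision means $G=0$.

The \emph{axis} of a configuration is the vector from its first particle to its last. We work modulo rotations, measure directions from the axis, and let $\Theta$ be the total rotation of the axis along a chain. Fix $J$ and the durations of the arcs. Take as unknowns the reduced state $z$ at each junction and the pair $(\chi,E)$ at each end with a collision. The \emph{chain equations} say that the solutions started from the two ends of each arc agree at its midpoint, modulo rotation. There are as many equations as unknowns.

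\begin{defn}
A chain is \emph{nondegenerate} if it lies on the horizontal line with the particles in order (so $J=\Theta=0$), the chain equations have invertible Jacobian there, and its continuation in $J$ has $d\Theta/dJ\neq0$ at $J=0$.
\end{defn}

A nondegenerate chain has \emph{rank} $m$ if it alternates between crossings with clusters of size $m-1$ and stays with clusters of size $m$, and each crossing lasts less time than the next stay.

\begin{prop}\label{prop:chain}
\emph{(a)} Given a finite list of clusters of size three, there is a chain of rank $3$ in which they occur as stays, in the given order.

\emph{(b)} Let a nondegenerate chain have a stay with cluster $C$, $|C|\ge3$, and let $A$ be $C$ without one of its end indices. Divide the stay into sufficiently short intervals. Then there is a nearby nondegenerate chain in which the stay is replaced by bounces with cluster $A$ over these intervals.
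\end{prop}

\subsection{Escapes}\label{sec:escapes}
Consider three unit masses with energy near $-1$ and small angular momentum $j$. Let $x$ join the members of a nearly radial binary, and let $Y$ join their midpoint to the third body. Put
\[
 \rho=|Y|,\qquad E=\tfrac12|\dot Y|^2-3/\rho,\qquad G=Y\wedge\dot Y,\qquad \ell=x\wedge\dot x .
\]
Let $\chi$ be the direction of the line through $Y$. Let $g$ be the angle from this line to the major axis of the binary's osculating ellipse, and put $y=(\ell,g)$.

Start on a section $\rho=R$, with $R$ large, near a collinear orbit on which the third body escapes parabolically. The tidal acceleration on $x$ is $O(|x|\rho^{-3})$ and $|x||\dot x|$ is bounded. So, as long as $\rho E\ge-1$,
\begin{equation}\label{neck}
 \dot\rho\ge\rho^{-1/2},\qquad dE/d\rho=O(\rho^{-4}),\qquad \dot\chi=O(\rho^{-2}),
\end{equation}
and $G$, $\ell$, the binary's energy and its Runge--Lenz vector change at rate $O(\rho^{-3})$. Stop when $\rho E=-1$, a condition which is met transversally, or else run forever. The final values of $E$, $\chi$ and $y$ are then continuous functions on the section. We write $e$ for the final value of $E$; it vanishes exactly on parabolic orbits. From now on $e$ and $y$, as functions on the section, denote final values. Incoming orbits are treated in the same way in backward time.

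For $j\ne0$ let $O_j$ be Lagrange's equilateral elliptic orbit with energy $-1$, taken modulo rotation. It is hyperbolic for small $j$ (lemma \ref{lem:hub}). Let $W^u(O_0)$ and $W^s(O_0)$ denote the manifolds of equilateral triple ejection and collision orbits. Binary collisions are regularized.

\begin{prop}\label{prop:patch}
There is $j_0>0$, and for each sign $\varsigma$ there is a rectangle $\mathcal U\subset\R^2$ with a continuous family of points of $W^u(O_j)\cap\{\rho=R\}$, indexed by $u\in\mathcal U$ and $|j|\le j_0$, with the following properties.
\begin{enumerate}
\item[(i)] These orbits leave the equilateral shape through nearly isosceles shapes with body $2$ at the apex. They reach a section close to Euler's shape, called the \emph{gate}. After the gate they stay nearly collinear, with body $3$ to the right of the binary $\{1,2\}$.
\item[(ii)] Put $\bar y=(\ell,-g)$. For all $|j|,|j'|\le j_0$, the system
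\begin{equation}\label{match}
 e(u,j)=0,\qquad e(u',j')=0,\qquad y(u,j)=\bar y(u',j')
\end{equation}
has no solution on the boundary of $\mathcal U\times\mathcal U$ and has nonzero degree.
\item[(iii)] At its solutions both orbits are free of binary collisions, and $\varsigma\ell>0$ for $\rho\geq R$, also in the limit.
\end{enumerate}
\end{prop}

We call these families and their mirror images \emph{outgoing patches}, and their time reversals \emph{incoming patches}. Make the line of escape horizontal. A patch then has a \emph{side}, that of the single body, and an \emph{apex}, up or down, according to where the middle body lies in the isosceles phase.

Time reversal composed with a reflection in either coordinate axis preserves $j$ and sends $y$ to $\bar y$. So \eqref{match} says that a binary leaving along one patch can arrive along another. The patch of arrival has either the same side and the opposite apex, or the opposite side and the same apex. Thus
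\begin{equation}\label{rule}
 \text{a bounce reverses the apex, a crossing keeps it,}
\end{equation}
and in both cases we may choose the sign of $\ell$.

\subsection{Encounters}
Take three bodies on a horizontal line. Raise or lower the middle one to form an equilateral triangle, rotate it through $k\pi/3$, and flatten it again. The apex is reversed $k$ times. Call the resulting braid $b_k$. For $k=1$ it is $\sigma_1$ if the apex starts up and $\sigma_2$ if it starts down. For $k=-1$ it is $\sigma_2^{-1}$ or $\sigma_1^{-1}$ respectively. Also $b_0=1$ and $b_{k+6}=\Delta^2b_k$, where $\Delta^2$ is the full twist, which is central in $B_3$.

\begin{prop}\label{prop:enc}
For each $\epsilon>0$ there is $k_*$ with the following property. Let $|k|\ge k_*$. Choose an incoming and an outgoing patch whose apexes differ by $k$ reversals. Then there are an interval $I\subset[-j_0,j_0]$, a continuous family of three-body solutions with energy $-1$ indexed by $(u^-,u^+,j)\in\mathcal U^-\times\mathcal U^+\times I$, and a continuous real function $K$ on this family, such that:
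\begin{enumerate}
\item[(i)] each solution runs from the incoming to the outgoing section, has no collision between the gates, and outside the gates is $\epsilon$-close modulo rotation to the orbits of $u^-$ and $u^+$;
\item[(ii)] the angle from its incoming to its outgoing line is $K$ modulo $\pi$;
\item[(iii)] $K$ is positive at one end of $I$ and negative at the other;
\item[(iv)] if $K$ is small and the incoming line is nearly horizontal, the braid between the gates is $b_k$.
\end{enumerate}
\end{prop}

We fix $\epsilon$ so small that parts (ii) and (iii) of proposition \ref{prop:patch} survive these perturbations.

\subsection{The itinerary of a braid}\label{sec:itin}
Write $\beta$ as a nonempty word in the $\sigma_i^{\pm1}$. For each letter choose a cluster of size three containing its two strands. Take the chain of rank $3$ that proposition \ref{prop:chain}(a) gives for this list. Some of its stays now carry a letter, and the others carry none.

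Consider a crossing of duration $T$ with cluster $A$, and the next stay, of duration $S>T$ with cluster $C\supset A$. Cut the stay into two parts of durations $(S+T)/2$ and $(S-T)/2$. Subdivide both finely, and replace the stay by bounces with cluster $A$. Give the sign $-$ to the bounces of the first part, and the sign $+$ to those of the second part and to the crossing. The signed durations add up to zero.

Give each junction of the former stay an integer $k$ with $|k|\ge k_*$. Take all but the last divisible by $6$. Make their sum the exponent $\pm1$ of the letter, or $0$ if there is no letter. We are free to choose the parity of the number of bounces. By \eqref{rule} we can therefore prescribe the incoming apex at the last junction of every former stay. We prescribe it so that $b_{\pm1}$ is the letter.

The result is a nondegenerate chain in which every arc has a cluster of size two and every junction a cluster of size three. Its arcs have durations $T_i^*$ and signs $\varsigma_i$. Each arc has a pair of patches matched as in \eqref{match}, with $\ell$ of sign $\varsigma_i$, and each junction has a family of encounters. Let $\Pi$ be the period of a binary with energy $-1$. For large $D$ choose integers
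\begin{equation}\label{ni}
 n_i=\varsigma_iD^{3/2}T_i^*/\Pi+O(1)
\end{equation}
whose sum over each crossing and the bounces after it is zero.

Suppose that a motion performs $b_k$ at each junction, and that along arc $i$ the binary makes $n_i$ full turns while the other bodies keep their order. Then its braid is $\beta$. Indeed, within one group of a crossing and its bounces, the full twists of $C$ commute with everything and cancel. The turns of the binary then cancel too, and only the letter is left.

It remains to prove the three propositions and to find a solution with this itinerary.

\section{Collision chains}

Reflection in the horizontal line splits the linearized chain equations into a longitudinal and a transverse part. By the same symmetry, a locally unique continuation of a collinear chain with $J=0$ is collinear.

\subsection{Bounces}
\begin{proof}[Proof of proposition \ref{prop:chain}(b)]
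Start a bounce of duration $\tau$ from a state $z$ near the stay. Write the relative position of the bouncing pair as $\tau^{2/3}x$, and divide time by $\tau$. Then $x$ obeys Kepler's equation with the perturbation $\tau^2(\mathcal T x+O(\tau^{2/3}))$, where $\mathcal T(z)$ is the tidal tensor of the other particles. By \eqref{LC} everything is smooth in $z$ and $\tau^{1/3}$.

The unknowns are the rescaled energy and the unit vector $n$ of ejection. There are two conditions. The next pericenter must occur at time $1$, and there $\tau^{-2}x\wedge\dot x$ must vanish. At $\tau=0$ the first condition fixes the energy nondegenerately, by Kepler's third law. The second becomes $n\wedge\mathcal Tn=0$. On the stay $\mathcal T=\operatorname{diag}(2c,-c)$ with $c>0$, so the horizontal direction is a simple root.

The implicit function theorem eliminates both unknowns. The bounce becomes a map of $z$. The quadrupole of the pair is $O(\tau^{4/3})$, so this map differs from the time $\tau$ flow of the $C$-system by $O(\tau^{7/3})$ in $C^1$. As the mesh tends to zero, the composition of these maps converges in $C^1$ to the flow along the stay. So the chain continues and remains nondegenerate.
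\end{proof}

\subsection{Three particles}
Take particles of masses $1,m,1$ on a line, and put $M=m+2$, $\mu=(m+1)/M$. During a stay the middle particle is merged with one neighbour. The two remaining particles are at distance $\rho$, with $p=\dot\rho$ and $\dot p=-M/\rho^2$. Put $P=p\sqrt{\rho/2M}$, so that the stay is parabolic when $P=\pm1$. A transverse variation of a stay is given by a direction $\vartheta$ and an angular momentum $J=\mu\rho^2\dot\vartheta$. The quantity
\[
 \tilde\vartheta=\vartheta+Jp/(\mu M)
\]
is constant along it. On a parabolic stay it is the variation of the asymptotic direction.

A crossing leads from a junction state $(\rho,p)$ to another, $(\rho',p')$. Call it \emph{regular} if its transverse variations that keep both collisions are freely parametrized by the initial $(\vartheta,J)$. In that case $\tilde\vartheta$ increases by $dJ$ along the crossing, for a number $d$. This number is unchanged by reflection and time reversal, and scaling multiplies it by a positive factor.

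\begin{lem}\label{lem:cross}
For each $P\in[-1,0)$ there is a regular crossing with this initial value, with $d\ne0$ and $0<P'<1$, that lasts less time than the next stay takes to reach its apocenter.
\end{lem}

\begin{proof}
Fix $\rho=1$ and $p<0$, and eject the left pair with energy $E$. The distance $\rho(t)$ from its center of mass to the right particle is concave, so some collision occurs before time $1/|p|$. For very negative $E$ the left pair collides first, and for large $E$ the right pair does. Both conditions are open. Hence there is a maximal interval $(E_*,\infty)$ of crossings, and $E_*$ leads to triple collision.

The distance from the left particle to the center of mass of the other two is also concave. For $E=E_*$ it tends to zero, so at some time its derivative is negative. This persists for $E$ near $E_*$, and so $P'<0$ there.

Now let $V=\sqrt{2E}\to\infty$. In the time $Vt$ the crossing tends to a uniform motion, and $p',P'\to\infty$. Let $a$ be the length of the left pair, and $\varphi$ the variation of its direction. On the first half of the crossing
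\[
 (a^2\dot\varphi)\dot{}=O\big(a^2|\varphi-\vartheta|\big),\qquad \mu\rho^2\dot\vartheta=J+O(a^2|\dot\varphi|),
\]
and $a$ increases. If the initial collision is kept, then $a^2\dot\varphi=0$ at $t=0$, and so $\varphi$ is constant up to a relative error $O(V^{-2})$. Thus these variations converge to the uniform transverse motions in which the left pair coincides at the start. The same holds for the right pair at the other end.

Modulo translations, the two limit spaces are hyperplanes in a space of dimension four. Take a motion in both with $\vartheta(0)=0$. It moves the left particle relative to the other two at a constant rate from zero, and its angular momentum is a nonzero multiple of that rate. So the hyperplanes are transverse, and $(\vartheta(0),J/V)$ are coordinates on their intersection. Therefore fast crossings are regular, with
\[
 d=O(1/V)+(p'-p)/(\mu M)\to\infty .
\]

By analyticity, the values of $E\in(E_*,\infty)$ at which the crossing is irregular or has $d=0$ form a discrete set. Avoid it, and take $E$ slightly below the first value at which $P'=1$. The time to the next apocenter is then as long as we like.
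\end{proof}

Let $\alpha$ be such a crossing with $P=-1$. Let $\gamma$ be one with $P>-1$ so close to $-1$ that the fall from the previous apocenter takes longer than $1/|p|$, hence longer than $\gamma$. Bars will denote time reversal. Two crossings, suitably scaled and reflected, can be joined by a stay that passes through one apocenter.

A \emph{passage} is a finite sequence of crossings joined in this way, with an infinite parabolic stay at each end. Along $\alpha\bar\alpha$ a particle arrives and leaves on the same side. Along $\alpha\gamma\bar\alpha$ and $\alpha\gamma\bar\gamma\gamma\bar\alpha$ a particle arrives on one side and a particle leaves on the other. The sum $\sum d$ over the crossings is nonzero for $\alpha\bar\alpha$. It is nonzero for at least one of the other two, since their sums differ by a nonzero multiple of $d(\gamma)$. We use only these passages with $\sum d\ne0$, and their mirror images. In each of them every crossing is shorter than the next stay.

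\begin{lem}\label{lem:three}
The periodic chain $(\gamma\bar\gamma)^L$ is nondegenerate. A passage has no nonzero variation that keeps the junction times, the parabolicity of its ends and its two asymptotic directions.
\end{lem}

\begin{proof}
On the line the force function $U$ is strictly convex modulo translations. So a longitudinal variation $\xi$ satisfies, in the mass metric,
\[
 \langle\xi,\dot\xi\rangle\dot{}=|\dot\xi|^2+U''(\xi,\xi)>0\quad\text{wherever }\xi\neq0 .
\]
At a collision whose time is fixed, the gap varies by $O(|t|^{4/3})$. Hence $\langle\xi,\dot\xi\rangle$ is continuous across junctions, where it equals $\mu\,\delta\rho\,\delta p$. On a periodic chain this forces $\xi=0$. On a passage, parabolicity gives $\delta\rho\,\delta p\ge0$ at the first junction and $\delta\rho\,\delta p\le0$ at the last, with the same result.

A transverse variation is determined by one value of $(\tilde\vartheta,J)$, and $\tilde\vartheta$ increases by $J\sum d$ in all. On the periodic chain, the variations with $J=0$ are therefore rotations, and $d\Theta/dJ=2Ld(\gamma)\ne0$. On a passage, fixing both directions gives $J=0$ and $\tilde\vartheta=0$.
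\end{proof}

\subsection{Opening a junction}
Suppose that a junction has collisions on both sides, and that its cluster $C$ has at least four elements. Regard $C$ as three particles: its first body, its interior and its last body. A single body arrives at one end of $C$, and a single body leaves from one end. Choose a passage with the same sides.

\begin{lem}\label{lem:open}
In a nondegenerate chain, such a junction can be replaced by a sufficiently small copy of the passage. The new chain is nondegenerate.
\end{lem}

\begin{proof}
Let the junction occur at time $0$. Scale the passage by $\eta^2$ in length and $\eta^3$ in time, and put its first junction at time $0$.

Describe the incoming arc by the coordinates $(z,\chi,E,G,t^*)$ of the pericenter to which it would continue. Substitute $G=\eta\tilde G$ and $t^*=\eta^3\tilde t$. Divide $w$ and the regularized time in \eqref{LC} by $\eta$. This shows that the state of the pair at time $0$, in the units of the passage, is smooth in $(z,\chi,E,\tilde G,\tilde t,\eta)$ up to $\eta=0$. At $\eta=0$ it lies on the parabola with axis $\chi$, angular momentum $\tilde G$ and pericenter time $\tilde t$. For $\eta>0$ these five variables are coordinates on the state at the new junction. Treat the outgoing arc in the same way.

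Along the passage use as variables the state of the $C$-system and the rescaled internal state of the three particles. The former changes by $O(\eta^3)$, and the tidal perturbation of the latter is $O(\eta^6)$.

The new chain equations are now smooth up to $\eta=0$, where they are triangular. One block consists of the old chain equations, since $G=t^*=0$ and all the copies of $z$ agree. The other block describes a passage with parabolic ends whose directions are the old unknowns $\chi$. Its Jacobian is invertible by lemma \ref{lem:three}. Now apply the implicit function theorem, with $J$ and $\eta$ as parameters. At $\eta=0$ the function $\Theta(J)$ is the old one.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:chain}(a)]
Let the list have $L$ entries. The chain $(\gamma\bar\gamma)^L$ with $m=N-2$ has rank $N-1$. Each of its $L$ periods has a stay whose cluster contains the corresponding entry.

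Suppose we have a chain of rank $n\ge4$ with stays containing the entries in order. Replace every stay by at least two bounces, using part (b). All arcs now have clusters of size $n-1$, and all junctions have collisions on both sides. Open every junction by lemma \ref{lem:open}. The old arcs become stays, and the new chain has rank $n-1$.

Near an opened junction with cluster $C$, both subclusters of size $n-1$ occur as stays. Any cluster of size three in $C$ lies in one of them. Looking at a junction in the interior of each old stay, we find the entries in order again. Repeat until the rank is $3$.
\end{proof}

\section{Three equal masses near triple collision}

Let $r^2$ be the moment of inertia of three unit masses, and let $s$ be their shape, a point on a sphere of curvature $4$. Let $U(s)$ be the force function at $r=1$. Put $v=\sqrt r\,\dot r$ and $'=d/d\tau=r^{3/2}d/dt$. For $j=0$ and $h=-1$, McGehee's equations \cite{McG74,Moe89} are
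\[
 r'=vr,\qquad v'=\tfrac12|s'|^2-r,\qquad \nabla_\tau s'=\nabla U-\tfrac12vs',
\]
on the manifold $\frac12(v^2+|s'|^2)+r=U$. They extend analytically to $r\le0$, and the orbits in $r=0$ represent solutions of zero energy. For $j\neq0$ there are extra terms, polynomial in $\varpi=j/\sqrt r$. When $j=0$, Sundman's function satisfies
\begin{equation}\label{sund}
 F=\tfrac12v^2+r=U-\tfrac12|s'|^2,\qquad F'=\tfrac12v|s'|^2 .
\end{equation}

Let $\La$ be an equilateral shape, where $U=3$. Let $\Eu$ be Euler's shape with body $2$ in the middle, where $U=5/\sqrt2$. Each gives two restpoints, $\La_\pm$ and $\Eu_\pm$, with $r=0$ and $v=\pm\sqrt{2U}$. We have $W^u(O_0)=W^u(\La_+)\cap\{r>0\}$, and similarly for $W^s(O_0)$ and $\La_-$.

\subsection{From Lagrange to Euler}
Consider the isosceles arc that runs from $\La$ through $\Eu$ to the opposite equilateral shape. On it $3\le U\le5/\sqrt2$. A variation $n$ normal to the arc satisfies
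\begin{equation}\label{normal}
 n''+\tfrac12vn'=(U_{nn}-4|s'|^2)\,n .
\end{equation}
The squared mutual distances are $1-\langle 2s,b\rangle$ for three unit vectors $b$ at angles $2\pi/3$ on the equator. If $c\in[0,\frac12]$ is defined by $|q_1-q_2|^2=1-c$, differentiation gives
\[
 U_{nn}=4\Big(\tfrac98(1-c)^{-5/2}-c(1-c)^{-3/2}+c(1+2c)^{-3/2}\Big)\ge\tfrac92 .
\]

\begin{lem}\label{lem:iso}
Take an isosceles orbit in $W^u(\La_+)$, with $r\ge0$, that leaves $\La$ towards $\Eu$. As long as $v\ge0$ it stays in the open arc, and the solution of \eqref{normal} that vanishes at $-\infty$ has $nn'>0$. The orbit with $r=0$ converges to $\Eu_+$, and along it $W^u(\La_+)$ and $W^s(\Eu_+)$ are transverse.
\end{lem}

\begin{proof}
By \eqref{sund}, $U\ge F>3$, so the orbit stays in the open arc. Also $4|s'|^2\le8(5/\sqrt2-3)<\frac92$. So the coefficient on the right of \eqref{normal} is positive, and $nn'>0$. In $r=0$ the function $v$ increases, and the only possible limit is $\Eu_+$.

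The manifold $W^s(\Eu_+)$ lies in $r=0$ and has codimension two. The tangent space of $W^u(\La_+)$ contains an isosceles variation with $\delta r\ne0$, and the normal variation $n$, which does not decay. They span a complement.
\end{proof}

Fix a contractible open set $\mathcal N$ of collision-free shapes containing the shapes along this connecting orbit and along its two images under cyclic relabelling. We take it invariant under the symmetries that fix $\La$, and away from the opposite equilateral shape.

At $\Eu$ the Hessian of $U$ has the eigenvalue $-7U/5$ along the arc and $29U/5$ across it. After division by $v$, the eigenvalues at $\Eu_+$ are
\[
 1,\qquad \lambda_\pm=-\tfrac14\pm\sqrt{237/80},\qquad \nu=-\tfrac14+i\omega,\quad\bar\nu,\qquad \omega=\sqrt{51/80}.
\]
Here $\lambda_+\approx1.47$ and $\lambda_-\approx-1.97$. No real part is the sum of a positive and a negative one. By Belitskii's theorem \cite{Bel}, this condition makes the time one map $C^1$-linearizable. Averaging the conjugacy over time and over the symmetries, we obtain equivariant $C^1$ coordinates in which the flow is
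\[
 (\xi_0,\xi_+,\xi_-,\zeta)\mapsto(e^{T}\xi_0,\;e^{\lambda_+T}\xi_+,\;e^{\lambda_-T}\xi_-,\;e^{\nu T}\zeta),\qquad \zeta\in\C .
\]
The collinear problem is $\zeta=0$, the isosceles problem is $\xi_\pm=0$, and Euler's homothetic orbit is the positive $\xi_0$-axis. The orbits of $W^u(\Eu_+)$ with $r>0$ are collinear. They are labelled by $\upsilon=\xi_+/\xi_0^{\lambda_+}\in\R$.

Take as gate a section $\xi_0=\delta$, with $\delta$ small enough for the range of $\upsilon$ under consideration. By lemma \ref{lem:iso}, $W^u(\La_+)$ meets an entry section $|\zeta|=\mathrm{const}$ in a $C^1$ graph over $(\xi_0,\xi_+)$. It therefore meets the gate in a surface parametrized by $\upsilon$ and the time of passage $T$. As $T\to\infty$,
\begin{equation}\label{spiral}
 \xi_+=\upsilon\delta^{\lambda_+},\qquad \xi_-\to0,\qquad \zeta=e^{\nu T}(\zeta_0+o(1)),\qquad \zeta_0\ne0 .
\end{equation}
The same holds after differentiating in $T$.

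\subsection{From Euler to infinity}
On the line put $a=q_2-q_1$, and let $\rho$ and $E$ be as in section \ref{sec:escapes}. The shape $\Eu$ is $a=2\rho/3$. Orient $\upsilon$ so that orbits with $\upsilon>0$ start out with $a<2\rho/3$. With $W=(\rho-\frac a2)^{-1}+(\rho+\frac a2)^{-1}-2/\rho$ and $f=2W_a$,
\[
 \ddot a=-2/a^2+f,\qquad \ddot\rho=-3/\rho^2+\tfrac32W_\rho,\qquad \tfrac14\dot a^2+\tfrac23E=1/a+W+h .
\]
For $a\le2\rho/3$ we have
\[
 0\le W\le\frac1{4\rho},\qquad 0\le a^2f\le\frac34,\qquad -\frac5{\rho^2}\le\ddot\rho\le-\frac3{\rho^2},
\]
and $f$ decreases with $\rho$.

\begin{lem}\label{lem:para}
There is $\upsilon_0>0$ whose orbit has $a<2\rho/3$ and $E>0$ forever and escapes parabolically. The function $e$ has an isolated zero at $\upsilon_0$ and changes sign there.
\end{lem}

\begin{proof}
Let $\upsilon>0$. Initially $E>0$ and $\dot\rho>0$, and $E$ decreases. While $E\ge0$ and $a\le2\rho/3$,
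\[
 (\tfrac12a\dot a)^2\le a+a^2W\le\tfrac79\rho<\tfrac83\rho\le(\tfrac23\rho\dot\rho)^2 .
\]
So $\sqrt r\,v=\frac12a\dot a+\frac23\rho\dot\rho$ is positive. By \eqref{sund} we get $U>U(\Eu)$, and $a=2\rho/3$ cannot be reached. Hence either $E$ becomes negative, or body $3$ escapes with $a<2\rho/3$. The first case is open and contains all small $\upsilon$, as it contains the homothetic orbit.

As $\upsilon\to\infty$ the orbits follow the branch of $W^u(\Eu_+)$ in $r=0$. On the regularized collinear collision manifold $v$ is proper and the flow is gradient-like, with no restpoints but $\Eu_\pm$ \cite{McG74}. So on this branch $a<2\rho/3$ and $v\to\infty$. Since $a\dot a=O(\sqrt\rho)$, it follows that $\rho E\to\infty$. The function $E-2/\rho$ increases, so once $\rho E>2$ the escape is hyperbolic. Hyperbolic escape is thus an open condition, and it holds for all large $\upsilon$.

Let $\upsilon_0$ be the supremum of the values for which $E$ becomes negative. Its orbit is parabolic. By McGehee's theorem \cite{McG73}, the parabolic orbits of the regularized collinear three-body problem form a real analytic hypersurface in the energy manifold. Since $W^u(\Eu_+)$ is analytic, either $\upsilon_0$ is an isolated parabolic value or all nearby values are parabolic. The second alternative contradicts the definition of $\upsilon_0$. So $e<0$ just below $\upsilon_0$ and $e>0$ just above it.
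\end{proof}

Call this orbit $\Gamma$. Choose the section $\rho=R$ far out, at a moment when $\Gamma$ is not in collision.

\begin{lem}\label{lem:sign}
As a point of the gate with $j=0$ tends to $\Gamma$, its final value is $y=B\zeta+o(|\zeta|)$, where $B$ is real linear and invertible. A transverse variation of $\Gamma$ whose final value has $g=0$ and $\ell\neq0$ has $\ell\ne0$ from the first binary collision on.
\end{lem}

\begin{proof}
Far out, the collinear states are those with $y=0$. The tidal torque is $O(|y|\rho^{-3})$, and $\dot\chi=-3\ell/4\rho^2$. Hence $|\dot y|=O(\rho^{-2})|y|$. So the value of $y$ at $\rho=R'$ differs from its final value by a relative error $O(R'^{-1/2})$. Up to $\rho=R'$ the flow is differentiable and preserves the collinear problem. Letting $R'\to\infty$ gives the first claim.

Along $\Gamma$ the energy relation bounds $a$, and $\ddot a\le-5/4a^2$. So $a$ has a first maximum, after which it falls to a collision. Rescale so that this maximum is $1$. At that moment $\rho\ge\frac32$. From then on $\frac12\dot a^2-2/a+\int_a^1f(a',\rho)\,da'$ does not increase, so $a\le1$ and $\dot a^2\le4/a-4$. The fall therefore takes time at least $\pi/4$. Since $\dot\rho\ge\sqrt{6/\rho}$, at the first collision
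\[
 \rho^{3/2}\ge(3/2)^{3/2}+3\sqrt6\,\pi/8,\qquad\text{so}\qquad\rho\ge2.8 .
\]

Let $\varphi$ be the variation of the direction of the binary, so that $\ell=a^2\dot\varphi$. The Runge--Lenz vector gives $g=\varphi+\frac12\ell\dot a-\chi$. The variational equations are
\[
 \dot\ell=-\kappa a^2\big(g-\tfrac12\ell\dot a\big),\qquad
 \dot g=\Big(\frac f2+\frac3{4\rho^2}\Big)\ell+\tfrac12\dot a\dot\ell,\qquad
 \kappa=\frac{\rho(3\rho^2+a^2/4)}{(\rho^2-a^2/4)^3}.
\]
From the first collision on, both $\kappa$ and $f$ are at most $\frac72\rho^{-3}$. Moreover
\[
 \int\tfrac72\rho^{-3}dt<0.21,\qquad\int\rho^{-2}dt<0.49,
\]
and each of $a^2$, $\frac12a^2|\dot a|$ and $\frac14a^2\dot a^2$ is at most $1$. Let the final value be $(1,0)$, and let $m$ be the supremum of $\max(|\ell|,|g|)$ over these times. Integrating back from infinity gives
\[
 |\ell-1|\le0.42\,m,\qquad |g|\le(0.105+0.368+0.42)\,m<m .
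\]
So $m=\sup|\ell|\le1/0.58$, and $|\ell-1|<0.73$.
\end{proof}

\subsection{The Lagrange orbit}
The hyperbolicity of very eccentric Lagrange orbits is known; see \cite{Moe89,HLS}. We need it uniformly. Write the configuration as
\[
 q_k=(e^{2\pi ik/3}Z_1+e^{-2\pi ik/3}Z_2)/\sqrt3,
\]
so that $\La$ is $Z_2=0$.

\begin{lem}\label{lem:hub}
For small $j\ne0$ the orbit $O_j$ is hyperbolic. The size of its local invariant manifolds, the rate of contraction in the time $\tau$, and the inclination lemma are uniform in $j$. As $j\to0$, the local manifolds at apocenter converge in $C^1$ to those of $O_0$.
\end{lem}

\begin{proof}
In the variables $(r,v,\varpi)$, the orbit $O_j$ converges to a cycle. The cycle consists of $\La_+$, the homothetic ellipse, $\La_-$ and the Lagrange parabola. The normal variational equation is
\[
 \ddot Z_2=\tfrac32Z_2/r^3 ,
\]
and its blown-up variables are $Z_2/r$ and $\sqrt r\,\dot Z_2$. At the restpoints $r^3=\frac{27}2t^2$, and the solutions are $|t|^p$ with $p=\frac12(1\pm\sqrt{13/9})$. One exponent exceeds $\frac23$ and the other is negative. So the restpoints are hyperbolic. Along either connecting orbit, a solution that is bounded in the blown-up variables has $Z_2\to0$ at both ends. But $|Z_2|^2$ is convex, so $Z_2=0$.

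A linear flow over a compact chain recurrent set is hyperbolic if it has no nonzero bounded orbit \cite{Sel}. This applies to the cycle. Hyperbolicity persists along nearby orbits, with uniform constants.

For the nonlinear statements replace $r$ by $\log r$. Near $O_j$ the vector field then has derivatives bounded uniformly in $j$, and it is bounded away from zero, because $|v|+|v'|$ is. The maps between sections spaced at unit intervals along $O_j$ thus form a uniformly hyperbolic sequence with uniform $C^2$ bounds. The Hadamard--Perron theorem \cite[\S6.2]{KH} gives the uniform statements. Each finite part of the sequence around apocenter converges to the corresponding part along the homothetic orbit. This gives the convergence of the manifolds.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:patch}]
The spiral $Y_0(T)=Be^{\nu T}\zeta_0$ in the $(\ell,g)$-plane is an orbit of a linear field $\Lambda$ with eigenvalues $\nu,\bar\nu$. Choose $T_0$ at which $g=0$ and $\varsigma\ell>0$. There $dg/dT\ne0$.

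Near $T_0$ the equation $g(T)+g(T')=0$ defines an analytic involution $T\mapsto T'$. The function $\ell(T)-\ell(T')$ is odd under it. It does not vanish identically. If it did, an arc of the spiral would also be an orbit, traversed backwards, of the mirror image of $\Lambda$. The two fields would be parallel on an open cone, so one would be a negative multiple of the other. This is impossible, because they have the same nonzero trace. Hence $(T_0,T_0)$ is an isolated solution of $Y_0(T)=\bar Y_0(T')$, of degree $\pm1$.

Take small intervals $I_0\ni\upsilon_0$ and $I_1\ni T_0$. Let $\mathcal U=I_0\times(I_1+2\pi m/\omega)$ in the coordinates $(\upsilon,T)$ of \eqref{spiral}, with $m$ large. Put $j=j'=0$ for the moment. As $m\to\infty$, the function $e$ tends uniformly to the function of $\upsilon$ in lemma \ref{lem:para}. On the zeros of $e$ we therefore have $\upsilon\to\upsilon_0$. There, by lemma \ref{lem:sign}, $y$ multiplied by $\exp(\pi m/2\omega)$ tends to $Y_0$. So we may deform $y$ to $Y_0$, and then $e$ to its limit, without meeting a solution on the boundary. The degree of \eqref{match} is $\pm1$.

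Before $\rho=R$ the orbit $\Gamma$ has finitely many collisions. If $I_1$ is small, lemma \ref{lem:sign} shows that the solutions pass each of them with $\ell\ne0$. After $\rho=R$ the relative change of $y$ is $O(R^{-1/2})$, so $\varsigma\ell>0$. This proves (iii). Property (i) holds by construction, with the shapes before the gate lying in $\mathcal N$.

The orbit segments involved form a compact subset of $\{r>0\}$. By lemma \ref{lem:hub} they continue to $W^u(O_j)$, and all three properties persist for small $j,j'$.
\end{proof}

\subsection{Turning the triangle}
Each revolution of $O_j$ turns the triangle by exactly $2\pi$, whatever $j$ is. To aim the departing body we need a loop whose rotation does depend on $j$.

\begin{lem}\label{lem:brake}
There is an isosceles brake orbit, with shapes in $\mathcal N$, along which $W^u(O_0)$ and $W^s(O_0)$ meet transversally.
\end{lem}

\begin{proof}
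Let $\vartheta$ be arclength from $\Eu$ along the isosceles arc. Along Euler's homothetic orbit, $v$ decreases from $v_0=\sqrt{2U(\Eu)}$ to $0$ at the brake point. The variations satisfy $\vartheta''+\frac12v\vartheta'+k\vartheta=0$ with $k=\frac75U(\Eu)$. Take the complex solution with $Q=\vartheta'/\vartheta\to v_0\nu$ as $\tau\to-\infty$.

The Riccati equation for $Q$ generates isometries of the hyperbolic upper half plane. At each instant they rotate about the point $Q_*=-v/4+i\sqrt{k-v^2/16}$. This point moves along the geodesic $|Q|=\sqrt k$ from $v_0\nu$ to $i\sqrt k$. The distance from $Q$ to $Q_*$ starts at zero and grows no faster than $Q_*$ moves. It cannot grow at that rate throughout, since $Q$ would have to stay on the geodesic behind $Q_*$, where the rotation is transverse to it. So at the brake point $Q$ is closer to $i\sqrt k$ than $v_0\nu$ is. But $v_0\nu$ is the point of the ray $\R_+\nu$ nearest to $i\sqrt k$. Hence $Q/\nu$ is not real.

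By \eqref{spiral}, the isosceles part of $W^u(\La_+)$ meets $v=0$ in a curve
\[
 (\vartheta,\vartheta')=\re\big(ce^{\nu T}(1,Q)\big)+o(e^{-T/4}),\qquad c\ne0,
\]
and this holds in the $C^1$ sense. The curve crosses $\vartheta'=0$ for arbitrarily large $T$, and each crossing is a brake point. Neither $\nu$ nor $Q/\nu$ is real, so both components of the tangent there are nonzero. The curve is therefore transverse to its image under time reversal, $\vartheta'\mapsto-\vartheta'$. In the normal directions the same conclusion follows from $nn'>0$ in lemma \ref{lem:iso}.
\end{proof}

Consider a homoclinic orbit of $O_j$ with shapes in $\mathcal N$. Follow it from an apocenter in the far past to one in the far future. Let $\Phi$ be the change of $\arg Z_1$, and let $\mathcal A=\int p\cdot dq$. Subtract from each the contribution of $O_j$ for the same number of revolutions, and pass to the limit. The amounts subtracted do not depend on $j$. Along a family of homoclinic orbits the energy is fixed, so the variation of $\int p\cdot dq$ is a boundary term. At apocenter this term is $j\,d\arg Z_1$. Therefore
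\begin{equation}\label{action}
 d\mathcal A/dj=j\,d\Phi/dj .
\end{equation}

\begin{lem}\label{lem:twist}
There are $0<j_1<j_2<j_0$ and a $C^1$ family of transverse homoclinic orbits of $O_j$, $j_1\le j\le j_2$, with shapes in $\mathcal N$ and $\Phi(j_1)\ne\Phi(j_2)$.
\end{lem}

The proof reads hyperbolicity off the actions of orbits, an idea familiar from length spectrum problems \cite{BDKL}.

\begin{proof}
By lemma \ref{lem:hub}, the orbit of lemma \ref{lem:brake} continues to a transverse homoclinic orbit $H$ for all small $j>0$. Work on the apocenter section, with $O_j$ at the origin and symplectic form $\Omega$. Let $a\in W^s_{\rm loc}$ be the $n$th return of $H$ after its excursion. Let $b\in W^u_{\rm loc}$ be the $n$th return before it. Both are nonzero.

Time reversal, composed with the isosceles reflection, preserves $j$ and $H$ and exchanges $a$ with $b$. So $|a|$ and $|b|$ are comparable. The period of $O_j$ in the time $\tau$ is at least a constant times $\log(1/j)$. We can therefore fix $n$ so that $|a|=O(j)$.

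As $j\to0$, the disc of $W^u$ through $a$ tends to $W^u_{\rm loc}$ in $C^1$. Likewise the disc of $W^s$ through $b$ tends to $W^s_{\rm loc}$. The two discs meet transversally at one point $c=a+b+o(|a|)$. The orbit of $c$ is a homoclinic orbit $H_2$ with two excursions. All four discs are Lagrangian. By Stokes' theorem for the reduced form $p\cdot dq-j\,d\arg Z_1$, the quantity
\[
 \delta(j)=\mathcal A(H_2)-2\mathcal A(H)-j\big(\Phi(H_2)-2\Phi(H)\big)
\]
is, up to sign, the symplectic area of the quadrilateral $0,a,c,b$ with sides in these discs. Thus
\[
 \delta(j)=\pm\Omega(a,b)+o(|a|^2)=O(j^2).
\]

We may relabel the bodies cyclically in the second excursion. This gives three families $H_2$, all with the same $\mathcal A(H)$ and $\Phi(H)$. Relabelling rotates the unstable plane through $2\pi/3$. Since $\Omega$ pairs the stable and unstable planes nondegenerately, for each small $j$ one of the three families has $|\Omega(a,b)|\ge\mathrm{const}\,|a|^2$. For that family $\delta(j)\ne0$.

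Suppose that $\Phi$ were constant on an interval $(0,j_*)$ for $H$ and for all three $H_2$. By \eqref{action} each $\delta$ would be affine in $j$. Being $O(j^2)$, each would vanish identically. This is a contradiction.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:enc}]
By reflection we may assume $k>0$. Put $I=[j_1,j_2]$. Rotate the incoming equilateral triangle through $k\pi/3$. It again has a horizontal side, and we place the outgoing patch with the opposite vertex as its apex.

Fix an integer $M$. We use the inclination lemma and the implicit function theorem as in the construction of a horseshoe. They give orbits that follow $u^-$ to $O_j$, run $M$ times along the homoclinic orbit of lemma \ref{lem:twist}, and leave along $u^+$. Between consecutive pieces these orbits make any prescribed large number of revolutions near $O_j$. They depend continuously on $(u^-,u^+,j)$, and they converge uniformly to the pieces as the numbers of revolutions grow. This gives (i).

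Between the gates the shape stays in $\mathcal N$. Let $K+k\pi/3$ be the change of $\arg Z_1$ between the gates, corrected at each end by the small angle between the line of escape and the base of the equilateral triangle determined by $Z_1$. Then (ii) holds. Since $\mathcal N$ is contractible, and $\arg Z_1$ is constant when an isosceles triangle is flattened onto its base, (iv) holds too.

Let $n$ be the total number of revolutions. Near $O_j$ the errors in the rotation sum geometrically, so
\[
 K+k\pi/3=2\pi n+M\Phi(j)+O(1).
\]
The bound $C$ on the last term does not depend on $M$, once all the numbers of revolutions are large. Choose $M$ with $M|\Phi(j_2)-\Phi(j_1)|>2C+4\pi$. For every large $k$ we can then choose $n$ so that $k\pi/3-2\pi n$ is within $\pi$ of $\frac12M(\Phi(j_1)+\Phi(j_2))$. This gives (iii).
\end{proof}

\section{Completing the proof of theorems \ref{thm:main} and \ref{thm:abs}}

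By scaling we may take $h=-1$. Fix $J$ and the itinerary of section \ref{sec:itin}, and let $D\to\infty$. We set up a shooting problem and compute its degree. Only uniform convergence is needed.

\subsection{Unknowns}
At each junction we take the unknowns $z,\chi^\pm,E^\pm$ of the chain equations, the parameters $u^\pm,j$ of the encounter, and an angle $\psi$. The signs $-$ and $+$ refer to the incoming and outgoing sides. On each arc we take the duration $T_i$.

Enlarge $z$ by the factor $D$, and divide its velocities by $\sqrt D$. Replace the particle $C$ by the three bodies of the encounter at its incoming gate, with the incoming line at angle $\psi$ to the axis. Give the $C$-system the angular momentum $J-j$; in the units of the chain this tends to zero. Rescale the triple by a factor $1+O(1/D)$ to make the total energy $-1$.

Follow Newton's equations for all $N$ bodies to the outgoing section. Continue until $\rho E=-1$ or $\rho=\sqrt D$, whichever comes first, and record the values $\hat e^+,\hat\chi^+,\hat y^+$ of $E,\chi,y$. This takes time $O(D^{3/4})$. The other bodies add tidal accelerations $O(|x|D^{-3})$ to $x$ and $O(\rho D^{-3})$ to $Y$. So the estimates of section \ref{sec:escapes} remain valid, and the recorded values converge uniformly to $e^+$, $\psi+K$ and $y^+$. In the units of the chain, the state of the $C$-system converges to $z$.

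Now restart at $\rho=\sqrt D$ with $\dot\rho>0$, $E=E^+/D$ and $\chi=\chi^+$. Keep the recorded $G$, $y$, the angle between $x$ and $Y$, and the state of the $C$-system. Fix the energy of the binary by the total energy. Run for the time $D^{3/2}T_i/2$.

In the units of the chain, replace the binary by its center of mass. The restarting point then tends, in the variables \eqref{LC}, to the ejection with data $(z,\chi^+,E^+)$. The size of the binary adds accelerations $O(D^{-2}|w|^{-8})$, and $|w|$ starts at $D^{-1/4}$. Their total effect in \eqref{LC} is
\[
 O\Big(D^{-2}\int_{D^{-1/4}}^{1}|w|^{-7}\,d|w|\Big)=O(D^{-1/2}).
\]
So the outer motion converges uniformly to the first half of an arc of the chain. Meanwhile the energy of the binary is $-1+o(1)$. Its angular momentum and its Runge--Lenz vector change by $O(\int\rho^{-3}dt)=o(1)$.

Do the same in backward time from the next junction.

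\subsection{Equations}
At each junction we impose
\begin{equation}\label{eqA}
 \hat e^\pm=E^\pm/D,\qquad \hat\chi^\pm=\chi^\pm .
\end{equation}
A premature stop has $\hat e\le-D^{-1/2}$. So \eqref{eqA} implies that the stop occurred at $\rho=\sqrt D$ and that the restart changed nothing.

At the middle of each arc we match the reduced outer states, the values of $\ell$, and the directions of the binary's major axis. It remains to match the position of the binary on its ellipse. Let $\theta^+$ be the angle from the axis of the configuration to $x$, lifted continuously from the outgoing gate, where it is near $0$. Define $\theta^-$ in the same way from the next incoming gate. We impose
\begin{equation}\label{eqB}
 \theta^+-\theta^-=2\pi n_i .
\end{equation}
When $\ell\ne0$ these conditions determine the whole state modulo rotation, because both halves have energy $-1$ and angular momentum $J$. The binary has period $\Pi+o(1)$, so
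\[
 \theta^+-\theta^-=2\pi\varsigma_iD^{3/2}T_i/\Pi+o(D^{3/2}).
\]

\subsection{The degree}
Divide \eqref{eqB} by $2\pi\varsigma_iD^{3/2}/\Pi$ and use \eqref{ni}. The limit of our system as $D\to\infty$ consists of the following equations.
\begin{enumerate}
\item $T_i=T_i^*$, and the chain equations with durations $T_i$ and $J=0$.
\item On each arc, $e^+=e^-=0$ and $y^+-y^-=(0,\Xi)$. Here $\Xi$ depends only on the unknowns in (1), and it vanishes for the collinear chain.
\item At each junction, $\psi=\chi^-$ and $\psi+K=\chi^+$.
\end{enumerate}
Let the unknowns in (1) range over a small box about our chain. Let $u^\pm$ and $j$ range over their rectangles and intervals, and $\psi$ over a small interval about $0$.

The system (1) has a single, nondegenerate solution. So we may deform $\Xi$ and $\chi^\pm$ to zero in (2) and (3) without changing the solutions. By propositions \ref{prop:patch}(ii) and \ref{prop:enc}(i), the equations (2) can then be deformed to the systems \eqref{match} with $j=j'=0$, one for each arc. By proposition \ref{prop:enc}(iii), the equations (3) can be deformed to $\psi=0$ and an affine equation for $j$. No solution meets the boundary during these deformations. The result is a product of systems of nonzero degree. Hence the limit system has nonzero degree.

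Restrict to a small closed neighbourhood of its compact set of solutions; this does not change the degree. There, by proposition \ref{prop:patch}(iii), the orbits are collision-free and $\varsigma_i\ell$ is bounded below for $\rho\ge R$. So for large $D$ the shooting problem is defined and continuous there, including the lifts $\theta^\pm$, and it converges uniformly to the limit system. It therefore has a solution.

This solution is a collision-free orbit with energy $-1$ and angular momentum $J$. It closes up after a relabelling and a rotation by an angle that tends to the value $\Theta=0$ of the chain. Between the gates of each encounter its braid is $b_k$. Along each arc it is nearly horizontal, and by \eqref{eqB} the binary makes $n_i$ turns while the other bodies keep their order. By section \ref{sec:itin} it realizes $\beta$. Its diameter is of order $D$, so letting $D\to\infty$ gives infinitely many solutions. This proves theorem \ref{thm:main}.

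For theorem \ref{thm:abs} put $J=\sqrt D\,\tilde J$. Add $\tilde J$ to the unknowns, and add the equation that the total rotation of the axis is zero. In the limit, (1) becomes the chain equations with angular momentum $\tilde J$, together with $\Theta=0$. Since $d\Theta/dJ\ne0$, our chain is again a nondegenerate solution. The rest of the argument is unchanged. \qed

\section{Additional remarks}

\begin{remark}
The hypothesis $N\ge4$ enters through the bodies that stay out of an encounter. They absorb the difference $J-j$, so each encounter can choose its own small nonzero angular momentum, of either sign. With three bodies $j=J$, and this freedom is lost.
\end{remark}

\begin{remark}
The solutions come from a nonzero degree. So when $\beta$ is pure they persist under small changes of the masses. The argument gives a neighbourhood of equal masses that depends on $\beta$ and $J$.
\end{remark}

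\begin{remark}
Like the solutions of \cite{MM}, ours spell the desired word only after a great deal of cancellation. The binary makes of order $D^{3/2}$ turns that are later undone. The theorems describe the braids that occur, and not the unreduced words.
\end{remark}

\section{Conclusion}

For four or more equal masses in the plane, the integrals place only one restriction on the braid types of relative periodic solutions. None occurs when the energy is nonnegative, and all occur when it is negative.

\section{Some open problems}

{\sc Unequal masses.} The chains are built from convexity and analyticity, and the symmetry of the masses plays only a small part there. Equal masses are essential in lemmas \ref{lem:iso}, \ref{lem:para} and \ref{lem:sign}, and in the spiralling at Euler's restpoint, which fails when the middle mass dominates. Does theorem \ref{thm:main} hold for pure braids and all masses?

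{\sc Three bodies.} Is every reduced syzygy sequence realized by three equal masses with zero angular momentum? The way out of triple collision described in proposition \ref{prop:patch} is still available. What is missing is a substitute for the pericenter passage of $O_j$.

{\sc Orbit counts.} In the two center problem the number of periodic syzygy sequences grows at most quadratically with their length \cite{DM}. Here every braid type occurs, so their number grows exponentially with the length of the reduced word. How does it grow with the period, at fixed $h$ and $J$? This asks how large $D$ must be for a given braid, and our limiting argument gives no bound.

\begin{thebibliography}{99}

\bibitem{BDKL} P. B\'alint, J. De Simoi, V. Kaloshin and M. Leguil, Marked length spectrum, homoclinic orbits and the geometry of open dispersing billiards, \emph{Comm. Math. Phys.} 374 (2020), 1531--1575.

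\bibitem{Bel} G. R. Belitskii, Functional equations and conjugacy of local diffeomorphisms of a finite smoothness class, \emph{Funct. Anal. Appl.} 7 (1973), 268--277.

\bibitem{BN} S. Bolotin and P. Negrini, Variational approach to second species periodic solutions of Poincar\'e of the 3 body problem, \emph{Discrete Contin. Dyn. Syst.} 33 (2013), 1009--1032.

\bibitem{Dev} R. Devaney, Triple collision in the planar isosceles three body problem, \emph{Invent. Math.} 60 (1980), 249--267.

\bibitem{DM} H. R. Dullin and R. Montgomery, Syzygies in the two center problem, \emph{Nonlinearity} 29 (2016), 1212--1237.

\bibitem{FG} M. Fontaine and C. Garc\'ia-Azpeitia, Braids of the $N$-body problem by cabling a body in a central configuration, arXiv:1906.07702.

\bibitem{Gerver} J. Gerver, The existence of pseudocollisions in the plane, \emph{J. Differential Equations} 89 (1991), 1--68.

\bibitem{HLS} X. Hu, Y. Long and S. Sun, Linear stability of elliptic Lagrangian solutions of the planar three-body problem via index theory, \emph{Arch. Ration. Mech. Anal.} 213 (2014), 993--1045.

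\bibitem{KKS} Y. Kajihara, E. Kin and M. Shibayama, Braids, metallic ratios and periodic solutions of the $2n$-body problem, arXiv:2204.01420.

\bibitem{KKS2} Y. Kajihara, E. Kin and M. Shibayama, A study of braids arising from simple choreographies of the planar Newtonian $N$-body problem, arXiv:2505.01867.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem{MB} C. Marchal and G. Bozis, Hill stability and distance curves for the general three-body problem, \emph{Celestial Mech.} 26 (1982), 311--333.

\bibitem{MaMc} J. Mather and R. McGehee, Solutions of the collinear four body problem which become unbounded in finite time, \emph{Lecture Notes in Physics} 38 (1975), 573--597.

\bibitem{McG73} R. McGehee, A stable manifold theorem for degenerate fixed points with applications to celestial mechanics, \emph{J. Differential Equations} 14 (1973), 70--88.

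\bibitem{McG74} R. McGehee, Triple collision in the collinear three-body problem, \emph{Invent. Math.} 27 (1974), 191--227.

\bibitem{Moe81} R. Moeckel, Orbits of the three-body problem which pass infinitely close to triple collision, \emph{Amer. J. Math.} 103 (1981), 1323--1341.

\bibitem{Moe89} R. Moeckel, Chaotic dynamics near triple collision, \emph{Arch. Rational Mech. Anal.} 107 (1989), 37--69.

\bibitem{MM} R. Moeckel and R. Montgomery, Realizing all reduced syzygy sequences in the planar three-body problem, \emph{Nonlinearity} 28 (2015), 1919--1935.

\bibitem{Mont98} R. Montgomery, The $N$-body problem, the braid group, and action-minimizing periodic solutions, \emph{Nonlinearity} 11 (1998), 363--376.

\bibitem{Book} R. Montgomery, \emph{Four Open Questions for the $N$-Body Problem}, Cambridge University Press, 2024.

\bibitem{Moore} C. Moore, Braids in classical dynamics, \emph{Phys. Rev. Lett.} 70 (1993), 3675--3679.

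\bibitem{MH} M. Morse and G. Hedlund, Symbolic dynamics II. Sturmian trajectories, \emph{Amer. J. Math.} 62 (1940), 1--42.

\bibitem{Sel} J. Selgrade, Isolated invariant sets for flows on vector bundles, \emph{Trans. Amer. Math. Soc.} 203 (1975), 359--390.

\bibitem{Xia} Z. Xia, The existence of noncollision singularities in Newtonian systems, \emph{Ann. of Math.} 135 (1992), 411--468.

\bibitem{Yu} G. Yu, Simple choreographies of the planar Newtonian $N$-body problem, \emph{Arch. Ration. Mech. Anal.} 225 (2017), 901--935.

\end{thebibliography}

\end{document}
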